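# On the Self-Similar Onset of Gelation for a Homogeneous Coagulation Equation.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider the Cauchy problem for Smoluchowski's coagulation equation

$$\partial_t f=\frac12\int_0^xK(x-y,y)f(x-y)f(y)\,dy-f(x)\int_0^\infty K(x,y)f(y)\,dy,\qquad f(0)=f_{in},\tag{1.1}$$

$$K(x,y)=(xy)^{\lambda/2},\qquad 1<\lambda<2.\tag{1.2}$$

For these kernels the mass $\int xf\,dx$ is constant up to a finite time $T_g$, when it starts to escape to infinitely large clusters [EMP]. Escobedo and Velázquez [EV1] single out two problems about this transition: the form of $f$ as $t\to T_g$, and its behaviour afterwards. They attack the second by linearizing around $x^{-(3+\lambda)/2}$, which led them to classical solutions that lose mass [EV2]. The present paper is about the first problem.

The scaling hypothesis predicts that, for rapidly decaying data,

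$$f(t,x)\approx R(t)^{-\tau}\varphi\big(x/R(t)\big),\qquad R(t)=\big(\sigma(T-t)\big)^{-1/\sigma},\qquad \sigma=1+\lambda-\tau,\tag{1.3}$$

as $t\to T=T_g$, with a universal exponent $\tau\in(2,1+\lambda)$. Dimensional analysis does not determine $\tau$. The value $(3+\lambda)/2$ was proposed in [HEZ, vDE], and it is correct for the solvable kernel $\lambda=2$ [MP]. For $\lambda<2$, numerical and asymptotic work [Le, EF] indicates a different value, fixed by a nonlinear eigenvalue problem.

Rigorous results are scarce. The closest is that of Breschi and Fontelos [BF], who obtained self-similar solutions for $\lambda$ near $2$ by perturbation. As noted in [BNV], their positivity was only argued formally. Positive profiles were constructed in [BNV] for the diagonal kernel with large homogeneity. For (1.2) we know of no earlier proof that a nonnegative rapidly decaying profile exists, or that some solution of finite mass behaves as in (1.3).

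We prove the following.

- For every $\lambda\in[8/5,2)$ exactly one exponent $\tau$ admits a profile, and the profile is unique up to dilation. It is positive and has an exponentially small tail. The exponent satisfies $1+3\lambda/4<\tau<(3+\lambda)/2$.
- For every such $\lambda$ there are smooth compactly supported data whose solution gels as in (1.3).
- For $\lambda$ close to $2$ the profile attracts a large set of data, including the monodisperse ones.

The range $1<\lambda<8/5$ remains open, and so does attraction for general $\lambda$ and general data.

The main step is to find a comparison principle. We write the profile equation for the logarithmic derivative of a Laplace transform. After completing a square, it becomes a fixed point problem for an order preserving map. The profile is a standing bistable front of this map, and $\tau$ is the parameter for which the speed vanishes. Once this is seen, we can use ideas from the theory of bistable fronts [Ch, FZ]. For the initial value problem we use the topological selection of unstable modes familiar from blow-up theory [BK, MZ]. We also use weighted norms of Laplace transforms as in [CLT], and perturb a solvable kernel in the spirit of [CT].

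Section 2 contains the statements and the change to Laplace variables. The comparison principle is proved in Section 3. The profile is constructed in Section 4, estimated in Section 5 and shown to be unique in Section 6. Section 7 treats the initial value problem. Some computations are left to Appendices I and II.

## 2. The Self-Similar Equation

We write $\alpha=\lambda/2$, $\delta=1-\alpha$ and $D=p\,\partial_p$. Measures live on $(0,\infty)$, are nonnegative unless stated otherwise, and are often written as densities. We put $M_k(\mu)=\int x^k\mu(dx)$. Narrow convergence means convergence against bounded continuous functions. The letters $c,C$ denote positive constants.

A solution of (1.1) is a family of measures with $M_0+M_1$ bounded which satisfies, for bounded continuous $\chi$,

$$\frac d{dt}\int\chi f=\frac12\iint(xy)^\alpha\big[\chi(x+y)-\chi(x)-\chi(y)\big]f(dx)f(dy).$$

We always assume $0<M_0(f_{in})+M_2(f_{in})<\infty$. Since $K\le(1+x)(1+y)$, [No, Theorem 2.1] gives a maximal interval $[0,T)$ on which the solution is unique, conserves mass and has $M_2$ locally bounded. If $T<\infty$, then $M_2$ is unbounded. By Gronwall's lemma, higher moments that are initially finite remain locally bounded on $[0,T)$.

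For a measure $\mu$ let

$$\Phi_\mu(p)=\int(e^{-px}-1+px)\,\mu(dx),\qquad\psi_\mu(p)=\int x^\alpha(1-e^{-px})\,\mu(dx).$$

As long as a solution conserves mass, the choice $\chi=1-e^{-px}$ gives

$$\partial_t\Phi_f=\tfrac12\psi_f^2.\tag{2.1}$$

To an exponent $\tau\in(2,1+\lambda)$ we associate

$$\gamma=\tau-1,\qquad a=3-\tau\in(2\delta,1),\qquad\sigma=a-2\delta .$$

The right hand side of (1.3) satisfies (2.1) exactly when

$$(D-\gamma)\Phi_\varphi=\tfrac12\psi_\varphi^2.\tag{2.2}$$

**Definition 2.1.** A *profile* with exponent $\tau\in(2,1+\lambda)$ is a nonzero measure $\varphi$ which satisfies (2.2), $M_2(\varphi)<\infty$ and $\Phi_\varphi(p)\le Cp^\gamma$.

The last condition says that the mass of the self-similar solution in $\{x\ge1\}$ stays bounded as $t\to T$. If $\varphi$ is a profile, so are its *dilations* $r^{1+\lambda}\varphi(rx)$.

**Theorem 2.2.** *Let $8/5\le\lambda<2$. There is exactly one $\tau\in(2,1+\lambda)$ for which a profile exists, and*

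$$1+\frac{3\lambda}4<\tau<\frac{3+\lambda}2.\tag{2.3}$$

*The profile is unique up to dilation. It is a continuous positive function and, for some $A,c>0$,*

$$\varphi(x)\sim Ax^{-\tau}\ \text{ as }x\to0,\qquad\int_1^\infty e^{cx}\varphi(x)\,dx<\infty.\tag{2.4}$$

**Definition 2.3.** A solution $f$ *gels self-similarly* if $T<\infty$ and the following hold for one of the profiles of Theorem 2.2, with $R$ as in (1.3).

(i) $F_t(x)=R^\tau f(t,Rx)$ satisfies $x^2F_t\to x^2\varphi$ narrowly as $t\to T$.

(ii) The limit $f(T)$ exists, has the initial mass, and satisfies $\int_x^\infty yf(T,dy)\sim\frac A{\tau-2}x^{2-\tau}$ as $x\to\infty$.

(iii) No continuation of $f$ conserves mass on an interval $[0,T']$ with $T'>T$. Thus $T=T_g$.

**Theorem 2.4.** *For every $\lambda\in[8/5,2)$ there are nonnegative data $f_{in}\in C_c^\infty(0,\infty)$ whose solution gels self-similarly.*

**Theorem 2.5.** *For every $N\ge1$ there is $\lambda_N<2$ with the following property. If $\lambda_N<\lambda<2$ and the moments of $f_{in}$ satisfy $M_1^2M_4\le NM_2^3$, then the solution gels self-similarly.*

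Monodisperse data correspond to $N=1$, so Theorem 2.5 also covers the standard problem for the discrete equation.

### 2.1 Laplace variables.

Put $h_\mu=\Phi_\mu/p^2$ and $\ell_\mu=\psi_\mu/p$. The function $h_\mu$ determines $\mu$, since $\Phi_\mu''$ is the Laplace transform of $x^2\mu$. Define

$$J_cu(p)=\int_0^1t^{c-1}u(pt)\,dt,\qquad Iu(p)=\frac1{\Gamma(\delta)}\int_p^\infty(q-p)^{\delta-1}u(q)\,dq,\qquad B=(1+\alpha J_1)I.$$

The operator $J_c$ inverts $D+c$, and $DB=B(D+\delta)$.

**Proposition 2.6.** *For every measure, $J_\alpha\ell_\mu=Bh_\mu$.*

**Proof.** By Tonelli's theorem we may take $\mu$ to be the Dirac mass at $x$. Then $h_\mu$ and $\ell_\mu$ are the Laplace transforms of $x-y$ and of $x^\alpha$ on $0<y<x$. On such a density $u(y)$, the operator $I$ acts as multiplication by $y^{-\delta}$, and $J_c$ gives $y^{c-1}\int_y^\infty z^{-c}u(z)\,dz$. Both sides are therefore the transform of $(xy^{-\delta}-x^\alpha)_+/\delta$. ∎

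Equation (2.2) reads $(D+a)h=\ell^2/2$. Since $h_\varphi$ is bounded, it is equivalent to

$$h=\mathcal T_ah,\qquad\text{where}\quad\mathcal T_ah=\tfrac12J_a(\ell^2),\quad\ell=(D+\alpha)g,\quad g=Bh.\tag{2.5}$$

## 3. The auxiliary map.

The *slope* of a positive function is $\operatorname{sl}u=-Du/u$. Thus $\operatorname{sl}u_1\le\operatorname{sl}u_2$ means that $u_2/u_1$ is nonincreasing. The functions $\vartheta(r\,\cdot)$, $r>0$, are called the *dilates* of $\vartheta$.

**Lemma 3.1.** *Let $Q=(1+c_1J_k+c_2J_1)I$ with $c_1,c_2\ge0$ and $0<k\le1$. Let $u,v$ be positive and continuous, with $Qu$ and $Q(uv)$ finite. Suppose that $Qu$ is nonincreasing and $p^kQu$ is nondecreasing. If $v$ is nonincreasing, so is $Q(uv)/Qu$.*

**Proof.** We have

$$\frac{Q(uv)}{Qu}=v(\infty)+\int_0^\infty P_r\,d(-v)(r),\qquad P_r=\frac{Q(u1_{(0,r)})}{Qu}.\tag{3.1}$$

For $p\ge r$ the numerator of $P_r$ is $C_1p^{-k}+C_2p^{-1}$ with $C_i\ge0$, so $P_r$ is nonincreasing there. The kernel $Q(p,q)$ is a positive combination of the functions $(q-tp)_+^{\delta-1}$, $0<t\le1$, and so increases with $p$ for $p<q$. Hence $1-P_r=Q(u1_{(r,\infty)})/Qu$ increases for $p\le r$. ∎

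In the rest of this section $2\delta<a\le\alpha$. Let $\mathcal X_a$ be the set of measurable $\vartheta:(0,\infty)\to[0,\alpha]$ with

$$\limsup_{p\to0}\vartheta<\delta+a/2,\qquad\liminf_{p\to\infty}\vartheta>\delta.$$

Take $h>0$ with slope $\vartheta\in\mathcal X_a$. The integrals in (2.5) converge, and $g$ is $C^1$ with $g'=(1+\alpha J_2)Ih'<0$. With $\theta=\operatorname{sl}g$ we have

$$0<\theta=\frac{B(\vartheta h)}{Bh}-\delta\le\alpha-\delta,\qquad\ell=(\alpha-\theta)g=B[(1-\vartheta)h].\tag{3.2}$$

We define

$$\mathcal S_a\vartheta=\operatorname{sl}\mathcal T_ah=a-\ell^2/J_a(\ell^2).$$

This continuous function does not depend on the normalization of $h$.

**Proposition 3.2.** *The map $\mathcal S_a$ commutes with dilations, preserves the pointwise order, and satisfies $0<\mathcal S_a\vartheta<a$. It sends nondecreasing functions to nondecreasing functions. If nondecreasing $\vartheta_n$ with values in $[0,\alpha]$ converge a.e. to $\vartheta\in\mathcal X_a$, and $a_n\to a$, then $\mathcal S_{a_n}\vartheta_n\to\mathcal S_a\vartheta$ pointwise.*

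**Proof.** Completing a square gives

$$\ell^2=(2\alpha-a)(D+a)(g^2)+(\alpha-a+\theta)^2g^2 .$$

Applying $J_a$, we obtain

$$\mathcal S_a\vartheta=a-\frac{(\alpha-\theta)^2}{2\alpha-a+Z},\qquad Z(p)=\int_0^1t^{a-1}\big(\alpha-a+\theta(pt)\big)^2\exp\Big(2\int_{pt}^p\theta\,\frac{dq}q\Big)dt.\tag{3.3}$$

Because $a\le\alpha$, the right hand side increases with the function $\theta\in[0,\alpha]$. It vanishes for $\theta\equiv0$. By Lemma 3.1 with $Q=B$ and $k=1$, the function $\theta$ increases with $\vartheta$. This proves the order property and the bounds.

Dilation invariance is clear. A function is nondecreasing exactly when $\vartheta\le\vartheta(r\,\cdot)$ for all $r>1$, so this property is preserved.

For the last assertion normalize $h_n(1)=1$. Monotonicity gives, for large $n$, the bounds $h_n\le Cp^{-b}$ on $(0,1]$ and $h_n\le Cp^{-b'}$ on $[1,\infty)$, with fixed $b<\delta+a/2$ and $b'>\delta$. Dominated convergence applies. ∎

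We need two smaller classes.

- $\mathcal A_a$ consists of the continuous $\vartheta$ with values in $[0,\alpha]$ such that $\vartheta=O(p)$ at $0$ and $\vartheta=a+O(p^{-\eta})$ at infinity, for some $\eta>0$.
- $\mathcal R_a\subset\mathcal A_a$ consists of those with $0<\vartheta<a$, $\vartheta\sim cp$ at $0$ and $a-\vartheta\sim c'p^{-\sigma}$ at infinity.

Equivalently, the elements of $\mathcal R_a$ are the functions

$$\vartheta(p)=a-a\big(1+p\,w(p)\big)^{-\sigma},\qquad w\in C[0,\infty],\quad w>0.\tag{3.4}$$

In particular each of them lies between two dilates of any other.

**Lemma 3.3.** *Let $\vartheta\in\mathcal A_{a'}$ with $\delta+a/2<a'\le\alpha$. Then $\mathcal S_a\vartheta\sim cp$ at $0$, and $a-\mathcal S_a\vartheta\sim c'p^{a+2\delta-2a'}$ at infinity. In particular $\mathcal S_a\mathcal A_a\subset\mathcal R_a$.*

**Proof.** The function $h'$ is bounded, so $g'$ is continuous and negative on $[0,\infty)$. Thus $\ell=\ell(0)(1-c_0p+o(p))$ with $c_0>0$, and $\mathcal S_a\vartheta\sim2ac_0p/(a+1)$.

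At infinity $h\sim cp^{-a'}$. Dominated convergence in (3.2) gives $\theta\to a'-\delta$ and $\ell\sim cp^{\delta-a'}$. Hence $p^aJ_a(\ell^2)$ has a finite positive limit, and the claim follows. ∎

**Lemma 3.4.** *If $\vartheta_1\le\vartheta_2$ are distinct elements of $\mathcal A_a$, then $(\mathcal S_a\vartheta_1)(r\,\cdot)\le\mathcal S_a\vartheta_2$ for some $r>1$.*

**Proof.** Use (3.1) with $Q=B$, $u=h_1$ and the nonconstant function $v=h_2/h_1$. The proof of Lemma 3.1 gives

$$-P_r'(p)\ge\frac c{g_1(0)}\int_r^\infty q^{\delta-2}h_1\,dq\quad(p<r),\qquad-DP_r=(1-\theta_1)P_r>0\quad(p>r).$$

By Fatou's lemma, $\theta_2>\theta_1$ everywhere and $\theta_2-\theta_1\ge cp$ near $0$. By (3.3), the difference $\mathcal S_a\vartheta_2-\mathcal S_a\vartheta_1$ is also positive, and at least $cp$ near $0$.

At infinity $\theta_i\to a-\delta$ and $Z_i\to\infty$. Moreover

$$\frac{Z_2(p)}{Z_1(p)}\ge\frac{\int_0^pq^{a-1}(\alpha-a+\theta_2)^2g_1^2\,dq}{\int_0^pq^{a-1}(\alpha-a+\theta_1)^2g_1^2\,dq}.$$

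Both integrals converge as $p\to\infty$, so their quotient has a limit larger than $1$. Therefore the functions $w_i$ which represent $\mathcal S_a\vartheta_i$ in (3.4) satisfy $w_1<w_2$ on all of $[0,\infty]$. Hence $rw_1(r\,\cdot)\le w_2$ for $r$ close to $1$. ∎

**Proposition 3.5.** *Suppose that $\mathcal S_a$ has a fixed point $\vartheta^*\in\mathcal A_a$, and let $\vartheta\in\mathcal A_a$.*

*(a) The iterates $\vartheta_n=\mathcal S_a^n\vartheta$, $n\ge1$, stay between two dilates of $\vartheta^*$ and converge locally uniformly to a dilate of $\vartheta^*$.*

*(b) If $\mathcal S_a\vartheta\ge\vartheta$ or $\mathcal S_a\vartheta\le\vartheta$, then $\mathcal S_a\vartheta=\vartheta$.*

**Proof.** Both $\vartheta^*$ and $\vartheta_1$ belong to $\mathcal R_a$, which gives the first claim of (a). With $h_n(1)=1$ we then have $c\le(1+p)^ah_n\le C$. By (3.2), $p^{a-\delta}\ell_n$ is the convolution, in the variable $\ln p$, of a fixed integrable function with a uniformly bounded one. So the $\vartheta_n$ are locally equicontinuous.

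Let $r_n$ be the largest $r$ with $\vartheta^*(r\,\cdot)\le\vartheta_n$. This sequence is nondecreasing and bounded. Suppose that $\vartheta_n(\cdot/r_n)$ does not converge to $\vartheta^*$. Then $\vartheta_n(\cdot/r_n)\ge\vartheta^*+\zeta$ for infinitely many $n$, where $\zeta\ge0$ is a fixed nonzero continuous function with compact support. Lemma 3.4, applied to $\vartheta^*$ and $\vartheta^*+\zeta$, gives $r>1$ with $r_{n+1}\ge rr_n$ for these $n$. This is impossible, and (a) follows.

Suppose $\mathcal S_a\vartheta\ge\vartheta$ without equality. Lemma 3.4 gives $\vartheta_2\ge\vartheta_1(r\,\cdot)$ with $r>1$. Then $\vartheta_{n+1}\ge\vartheta_1(r^n\cdot)\to a$, which contradicts (a). The other case is symmetric. ∎

## 4. Solving (2.5).

From now on $\lambda\ge8/5$, that is $\delta\le1/5$. The bounds in (2.3) correspond to

$$a_-=\tfrac12+\delta,\qquad a_+=\tfrac12+\tfrac32\delta .$$

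The restriction on $\lambda$ is precisely the condition $a_+\le\alpha$. Let $\vartheta_a^0$ be the slope of $h_\mu$ for $\mu=x^{a-3}e^{-x}$. The next lemma is proved in Appendix I.

**Lemma 4.1.** *For $a\in[a_-,a_+]$ the function $\vartheta_a^0$ is nondecreasing, belongs to $\mathcal A_a$ and depends continuously on $a$. We have $\mathcal S_a\vartheta_a^0\ge\vartheta_a^0$ for $a=a_+$, and $\mathcal S_a\vartheta_a^0\le\vartheta_a^0$ for $a=a_-$. Neither inequality is an identity.*

**Proposition 4.2.** *For some $a\in(a_-,a_+)$ the map $\mathcal S_a$ has a nondecreasing fixed point in $\mathcal R_a$.*

**Proof.** *Step 1: a problem with obstacles.* Let $\beta_a=\mathcal S_a\vartheta_a^0$, a nondecreasing element of $\mathcal R_a$. By Lemmas 3.4 and 4.1 there is $r>1$ with

$$\mathcal S_{a_+}\beta_{a_+}\ge\beta_{a_+}(r\,\cdot),\qquad\mathcal S_{a_-}\beta_{a_-}\le\beta_{a_-}(\cdot/r).\tag{4.1}$$

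Fix a large $n$ and let $\Pi_a\vartheta=\min\{\beta_a(n\,\cdot),\max\{\beta_a(\cdot/n),\vartheta\}\}$. The nondecreasing functions with values in $[0,\alpha]$ form a compact convex subset of $L^1_{loc}$. On its product with $[a_-,a_+]$ consider the map

$$(\vartheta,a)\mapsto\Big(\Pi_a\mathcal S_a\Pi_a\vartheta,\ \text{ the point of }[a_-,a_+]\text{ nearest to }a+\delta+\tfrac14-\int_1^2\vartheta\,dp\Big).$$

It is continuous by Proposition 3.2, so the Schauder–Tychonoff theorem gives a fixed point $(\vartheta_n,a_n)$.

Suppose $\int_1^2\vartheta_n<\delta+\frac14$. Then $a_n=a_+$. By (4.1), the inequality $\vartheta_n\ge\beta_{a_+}(\rho\,\cdot)$ implies the same inequality with $\min(r\rho,n)$ in place of $\rho$. Starting from $\rho=1/n$ we reach $\vartheta_n=\beta_{a_+}(n\,\cdot)$. The integral of this function tends to $a_+$, a contradiction for large $n$. In the same way, $\int_1^2\vartheta_n>\delta+\frac14$ would force $\vartheta_n=\beta_{a_-}(\cdot/n)$, whose integral tends to $0$. Hence $\int_1^2\vartheta_n=\delta+\frac14$.

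Along a subsequence, $a_n\to a$ and $\vartheta_n\to\vartheta$ pointwise, with

$$\vartheta(0+)\le\delta+\tfrac14\le\vartheta(\infty).$$

Since $a>1/2$, we have $\vartheta\in\mathcal X_a$. The obstacles tend to $0$ and to $a$, so $\vartheta=\mathcal S_a\vartheta$. As $\mathcal T_a$ is quadratic, we may normalize $h$ so that $h=\mathcal T_ah$. Then

$$a-\vartheta=\frac{(\alpha-\theta)^2g^2}{2h}.\tag{4.2}$$

At infinity the right hand side is $p^{2\delta-\vartheta(\infty)+o(1)}$, and $\vartheta(\infty)>2\delta$. So $\vartheta=a+O(p^{-\eta})$. At the origin it is $p^{b-2(b-\delta)_++o(1)}$, where $b=\vartheta(0+)<a$. Hence $b=0$ or $b=2\delta$.

*Step 2: the value $b=2\delta$ is impossible.* Assume $b=2\delta$. Then $\theta\ge\delta$, the function $H=p^{2\delta}h$ is nonincreasing, and

$$p^\delta g(p)=\frac{2\Gamma(\delta)}{\Gamma(2\delta)}\int_0^\infty H(pt)\,\pi(dt),$$

where $\pi$ is the probability measure proportional to $B(1,t)t^{-2\delta}dt$. The kernel $B(1,t)$ equals $\alpha t^\delta/\Gamma(1+\delta)$ for $t<1$, and is at least $(1+\alpha)t^{\delta-1}/\Gamma(\delta)$ for $t>1$. Therefore

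$$\pi_-:=\pi((0,1))=\frac{\Gamma(1+2\delta)}{4\Gamma(1+\delta)^2}\ge\frac14,\qquad\pi((1,\infty))>\pi_-,\qquad\int_1^\infty\ln t\,\pi(dt)\ge\frac{(1+\alpha)\pi_-}\delta\ge\frac94 .$$

As $p\to0$, dominated convergence gives $\theta\to\delta$ and $\int H(pt)\pi(dt)/H(p)\to1$. By (4.2), $H$ has a finite limit $H_0$ at the origin.

Choose points $p$ at which $u=\vartheta(p)-2\delta$ is positive and tends to $0$. At these points $w=H(p)/H_0\le1$ tends to $1$. We have $H(pt)\le H_0$ for $t<1$, and $H(pt)\le wH_0t^{-u}$ for $t>1$. Dividing (4.2) by its limit at the origin, we find

$$1-\frac u\sigma\le\frac{(\pi_-+w\pi_u)^2}w\le(\pi_-+\pi_u)^2,\qquad\pi_u=\int_1^\infty t^{-u}\pi(dt).$$

The second inequality holds for small $u$, because the middle term increases with $w$ when $w>\pi_-/\pi_u$. Letting $u\to0$ gives $1/\sigma\ge9/2$. This contradicts $\sigma\ge a_--2\delta\ge3/10$.

*Step 3: behaviour at the origin.* Now $\vartheta(0+)=0$. So $g$ is bounded, and so is $h=\mathcal T_ah$. Suppose $\vartheta=O(p^k)$ with $0\le k<1$, and let $0<k'\le1$ with $k'<k+\delta$. Then $g'=(1+\alpha J_2)Ih'=O(p^{k'-1})$. Hence $\ell=\ell(0)+O(p^{k'})$, and $\vartheta=\mathcal S_a\vartheta=O(p^{k'})$. After finitely many steps we reach $\vartheta=O(p)$.

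Thus $\vartheta\in\mathcal A_a$, and $\vartheta\in\mathcal R_a$ by Lemma 3.3. Finally $a\ne a_\pm$, by Lemma 4.1 and Proposition 3.5(b). ∎

It remains to show that $h$ comes from a nonnegative measure. For this we use the flux of mass through the size $x$,

$$\mathcal F_\mu(x)=\iint_{y<x\le y+z}y\,(yz)^\alpha\,\mu(dy)\mu(dz).$$

**Lemma 4.3.** *Let $2\delta<a<1$ and $M_{1+\alpha}(\mu)+M_2(\mu)<\infty$. Then $\mathcal T_ah_\mu=h_{\hat\mu}$, where*

$$\hat\mu(x)=x^{-2}\mathcal F_\mu(x)+(1-a)\,x^{-\tau}\int_x^\infty y^{-a}\mathcal F_\mu(y)\,dy\ \ge0.\tag{4.3}$$

**Proof.** Let $\chi=e^{-px}-1+px$ and $\nu=x^{-2}\mathcal F_\mu$, so that $M_2(\nu)=M_{1+\alpha}(\mu)^2$. Integrating first in $x$ and then symmetrizing gives $\int\partial_x(\chi/x)\mathcal F_\mu\,dx=\psi_\mu^2/2$. Since $\partial_x(\chi/x)=x^{-2}(D-1)\chi$, this says $\ell_\mu^2/2=(D+1)h_\nu$. Hence

$$\mathcal T_ah_\mu=h_\nu+(1-a)J_ah_\nu,\tag{4.4}$$

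which is (4.3). ∎

Take $a$ and $h$ from Proposition 4.2. Starting from $\mu_0=x^{-\tau}e^{-x}$, let $\mu_{n+1}$ be the multiple of $\hat\mu_n$ with $h_{\mu_{n+1}}(1)=1$. The slopes of the $h_{\mu_n}$ are $\mathcal S_a^n\vartheta_a^0\in\mathcal A_a$, so the moments required in Lemma 4.3 are finite at each step.

By Proposition 3.5(a), the numbers $M_2(\mu_n)=2h_{\mu_n}(0)$ are bounded and $h_{\mu_n}\to c\,h(r\,\cdot)$ for some $r>0$. A subsequence of $x^2\mu_n$ converges on $[0,\infty]$. The limit has no atom at $0$ because $h(\infty)=0$, and an atom at infinity does not contribute for $p>0$. After rescaling we obtain a measure $\varphi$ with $h_\varphi=h$. Since $h\le C(1+p)^{-a}$, this is a profile, and its exponent satisfies (2.3).

## 5. Estimates on the profiles.

**Proposition 5.1.** *Let $\varphi$ be any profile, with any exponent. Then $\int_1^\infty e^{cx}\varphi<\infty$ for some $c>0$. As $p\to\infty$ we have $\operatorname{sl}h_\varphi=a+O(p^{-\sigma})$ and $\operatorname{sl}\ell_\varphi\to a-\delta$. If $a\le\alpha$, then $\operatorname{sl}h_\varphi$ is a fixed point of $\mathcal S_a$ in $\mathcal A_a$.*

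**Proof.** The bound on $\Phi_\varphi$ gives $M_k<\infty$ for $\gamma<k\le2$. By Lemma 4.3, $\varphi=\hat\varphi$. Integrating (4.3) against $x^k$, $k\ge2$, and using Tonelli's theorem, we get

$$(k-\gamma)M_k=\frac12\iint(yz)^\alpha\big[(y+z)^k-y^k-z^k\big]\varphi(dy)\varphi(dz)\le C_kM_{1+\alpha}M_{k-\delta}.\tag{5.1}$$

By induction all these moments are finite.

Put $Y(z)=\sum_{j=1}^nM_{j+1}z^{j-1}/j!$. We sum the identities (5.1) for $k=2,\dots,n+1$ with weights $z^k/k!$. Using $k-\gamma\ge ak/2$ and $M_{j+\alpha}\le X^{j-1}M_{1+\alpha}+X^{-\delta}M_{j+1}$, we find

$$aY(z)\le\big(2M_{1+\alpha}+X^{-\delta}Y(z)\big)^2\qquad\text{for }0\le z\le1/X .$$

We have $aY(0)=M_{1+\alpha}^2$. If $X$ is large, independently of $n$, the value $aY=9M_{1+\alpha}^2$ violates this inequality. By continuity $Y(1/X)$ is bounded uniformly in $n$, which gives the exponential moment.

Next, $\ell\le\alpha Bh\le Cp^{\delta-a}$. Hence $p^ah=\frac12\int_0^pq^{a-1}\ell^2dq$ increases to a finite limit, and $0<a-\operatorname{sl}h=\ell^2/2h=O(p^{-\sigma})$. From $\ell=B[(1-\operatorname{sl}h)h]$ we get $\ell\sim cp^{\delta-a}$. This may be differentiated because $\ell$ is convex. Finally $M_3<\infty$ gives $\operatorname{sl}h=O(p)$ at the origin. ∎

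**Proposition 5.2.** *The profile of Section 4 is continuous and positive, and satisfies (2.4).*

**Proof.** Let $\kappa=\gamma-\alpha$, which lies in $(0,1/2)$ by (2.3), and let $u=x^\tau\varphi$. Multiplying (4.4) by $p^a$ and letting $p\to\infty$ shows that

$$A=(1-a)\int_0^\infty y^{-a}\mathcal F_\varphi\,dy$$

is finite. From $\psi\le Cp^\kappa$ we have $\int_z^\infty y^\alpha\varphi\le Cz^{-\kappa}$. Hence $\int_x^{2x}u\,dy/y\le C$, and by (4.3)

$$u(x)\le A+x^{\tau-2}\mathcal F_\varphi(x),\qquad x^{\tau-2}\mathcal F_\varphi(x)\le Cx^\sigma\int_0^1t^{-\kappa}(1-t)^{-\kappa}u(xt)\,dt .$$

In the variable $\ln x$, the last integral is a convolution with a square integrable kernel which decays exponentially. We apply Young's inequality twice on the dyadic subintervals of $(0,X]$. The uniform $L^1$ bound for $u$ becomes an $L^2$ bound and then an $L^\infty$ bound.

So $\mathcal F_\varphi$ is the convolution of two functions in $L^2_{loc}[0,\infty)$, and is continuous. By (4.3), $\varphi$ is continuous and $u(0+)=A>0$.

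If the support of $\varphi$ had a largest point $X$, then $\mathcal F_\varphi$, and hence $\varphi$, would be positive on $(X,2X)$. So the support is unbounded, $\mathcal F_\varphi$ vanishes on no half-line, and the second term of (4.3) is positive everywhere. ∎

## 6. On the other solutions of (2.5).

**Proof of Theorem 2.2.** Only uniqueness remains. Let $a$, $h$ and $\vartheta=\operatorname{sl}h$ belong to the profile of Section 4. Let $\tilde\varphi$ be any profile, with parameter $\tilde a\in(2\delta,1)$.

*The case $\tilde a\le\alpha$.* We have

$$\mathcal T_{\tilde a}h=J_{\tilde a}(D+a)h=h+(a-\tilde a)J_{\tilde a}h.$$

The quotient $J_{\tilde a}h/h$ is nondecreasing because $\vartheta$ is. Hence $\vartheta_1=\mathcal S_{\tilde a}\vartheta$ lies entirely above or entirely below $\vartheta$. By Proposition 3.2, $\mathcal S_{\tilde a}\vartheta_1$ and $\vartheta_1$ are ordered in the same way.

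Since $a>\delta+\frac12>\delta+\tilde a/2$, Lemma 3.3 gives $\vartheta_1\in\mathcal A_{\tilde a}$ and $\tilde a-\vartheta_1\sim cp^{\tilde a+2\delta-2a}$. By Propositions 5.1 and 3.5(b), $\vartheta_1$ is a fixed point of $\mathcal S_{\tilde a}$, so it belongs to $\mathcal R_{\tilde a}$. Comparing the exponents at infinity gives $\tilde a=a$.

By Proposition 3.5(a), $\operatorname{sl}h_{\tilde\varphi}$ is then a dilate of $\vartheta$. Equation (2.5) fixes the multiplicative constant, so $\tilde\varphi$ is a dilation of $\varphi$.

*The case $\tilde a>\alpha$.* Formula (3.3) is no longer monotone, and we compare the slopes of $\ell$ instead. Put $k=\tilde a-\delta\in(3/5,\alpha)$. From $IJ_{\tilde a}=J_kI$ and partial fractions, $\tilde\ell=\ell_{\tilde\varphi}$ solves $\tilde\ell=\frac12Q(\tilde\ell^2)$, where

$$Q=(D+\alpha)(D+1+\alpha)J_1J_kI=\Big(1+\frac{(\alpha-k)(1+\alpha-k)}{1-k}J_k+\frac{\alpha\delta}{1-k}J_1\Big)I .$$

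Let $\ell_0=(1+p)^{-1/2}$ and $L=Q(\ell_0^2)$. We check in Appendix I that, for some $r>1$,

$$(\operatorname{sl}\ell_0)(r\,\cdot)\le\operatorname{sl}L\le k.\tag{6.1}$$

The slope of $\tilde\ell$ is positive, behaves like $cp$ at the origin and tends to $k>1/2$ at infinity. Hence $\operatorname{sl}\tilde\ell\ge(\operatorname{sl}\ell_0)(\rho\,\cdot)$ for some $\rho>0$. Lemma 3.1 with $u=\ell_0^2(\rho\,\cdot)$, together with (6.1), gives the same inequality with $r\rho$ in place of $\rho$. Iterating, we obtain $\operatorname{sl}\tilde\ell\ge1/2$ everywhere, which is false near $0$. So this case does not occur. ∎

## 7. The initial value problem.

We first reduce Definition 2.3 to its first condition and a bound.

**Lemma 7.1.** *Suppose that (i) holds and that, for $t$ close to $T$,*

$$\Phi_{F_t}(p)\le C(p^\gamma+R^{-\nu}p^b),\qquad\text{with }\ \nu\ge0,\quad1<b<1+\alpha,\quad2b-2\nu<\lambda+\gamma .$$

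*Then $f$ gels self-similarly.*

**Proof.** Some moment of $F_t$ of order less than $1+\alpha$ is bounded. Hence $\psi_{F_t}\to\psi_\varphi$ and $\psi_{F_t}\le Cp$. From $\ell\le\alpha Bh$ we also get $\psi_{F_t}\le C(p^{\gamma-\alpha}+R^{-\nu}p^{b-\alpha})$. We integrate (2.1) from a time $t_0$ close to $T$, using the variable $q=R(t)p$:

$$\Phi_f(T-,p)-\Phi_f(t_0,p)=\frac{p^\gamma}2\int_{R(t_0)p}^\infty\psi_{F_t}(q)^2\,q^{-\gamma-1}dq .$$

For $p\le1$ we have $R\ge q$, so dominated convergence applies as $p\to0$. By (2.2) and (2.4), $\frac12\int_0^\infty\psi_\varphi^2q^{-\gamma-1}dq=A\Gamma(-\gamma)$. Therefore

$$\Phi_f(T-,p)\sim A\Gamma(-\gamma)p^\gamma\qquad\text{as }p\to0.$$

The limit $f(T)$ exists in total variation, since $M_\alpha$ is bounded. It has the initial mass, because $\Phi_f(T-,p)=o(p)$. By convexity, $\int(1-e^{-px})xf(T,dx)\sim\gamma A\Gamma(-\gamma)p^{\gamma-1}$, and Karamata's Tauberian theorem gives (ii).

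Suppose that mass were conserved on $[0,T']$ with $T'>T$. By (2.1), $\Phi_f\ge cp^\gamma$ for $t\in[T,T']$ and $p\le1$. Hence $J_\alpha\ell_f=Bh_f\ge cp^{\delta-a}$ there. But (2.1) also gives $\int_T^{T'}\psi_f^2dt\le2M_1p$, and so $\int_T^{T'}J_\alpha\ell_f\,dt\le Cp^{-1/2}$. As $p\to0$ this contradicts $a>\delta+\frac12$. ∎

### 7.1 Proof of Theorem 2.4.

Fix a profile $\varphi$. Put $R=(1-\sigma t)^{-1/\sigma}$, $s=\ln R$ and $\xi=\ln p$, and let $\|\cdot\|$ be the norm of $L^2(d\xi)$. For a possibly signed measure let $H_\mu=p^{-\lambda}\Phi_\mu$ and $U_\mu=p^{-\alpha}\psi_\mu$. Their Fourier transforms are $\Gamma(-\lambda-iy)M_{\lambda+iy}(\mu)$ and $-\Gamma(-\alpha-iy)M_{\lambda+iy}(\mu)$. Thus $U_\mu=\mathcal MH_\mu$, where $\mathcal M$ has the symbol

$$-\frac{\Gamma(-\alpha-iy)}{\Gamma(-\lambda-iy)}\sim-(-iy)^\alpha .$$

This is a smooth symbol of order $\alpha$, with negative real part for large $|y|$. By (2.1), the function $w=H_{F_t}-H_\varphi$ solves

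$$\partial_sw=\mathcal Lw+\tfrac12(\mathcal Mw)^2,\qquad\mathcal L=-\partial_\xi-\sigma+U_\varphi\mathcal M.\tag{7.1}$$

*The nonlinear term.* For $\mu\ge0$ we have $|\partial_\xi^nH_\mu|\le C_nH_\mu$ and $|\partial_\xi^nU_\mu|\le C_nU_\mu$, as one checks on Dirac masses. So while $\|w\|\le1$, every Sobolev norm of $w$ is bounded. By interpolation, the Sobolev norm of order two is at most $C\|w\|^{3/4}$. Therefore

$$\|w\|_\infty\le C\|w\|^{3/4},\qquad\|(\mathcal Mw)^2\|\le C\|w\|^{3/2}.\tag{7.2}$$

From $M_{1+\alpha}=c\int\Phi\,p^{-2-\alpha}dp$ and $\Phi\le M_2p^2/2$ we obtain

$$|M_{1+\alpha}(\mu_1)-M_{1+\alpha}(\mu_2)|^2\le C\|H_{\mu_1}-H_{\mu_2}\|_\infty\big(M_2(\mu_1)+M_2(\mu_2)\big).\tag{7.3}$$

Moreover

$$\partial_sM_2(F_t)=-aM_2(F_t)+M_{1+\alpha}(F_t)^2.\tag{7.4}$$

Hence the solution continues for as long as $\|w\|\le1$.

*The linear term.* With $\rho=\sqrt{U_\varphi}$, write $U_\varphi\mathcal M=\rho\mathcal M\rho+\rho[\rho,\mathcal M]$. We have $|\partial_\xi^n\rho|\le C_n\rho$, and $\rho\to0$ as $\xi\to\pm\infty$. The commutator has order $\alpha-1<0$, so the second term is compact. The symbol of $\mathcal M$ is the sum of one with nonpositive real part and one with compact support. Thus $\mathcal L+\sigma$ is the sum of three operators: $-\partial_\xi$, a dissipative operator of relative bound zero, and a compact operator.

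The first two together generate a contraction semigroup [EN, III.2.7], and a compact perturbation does not change the essential growth bound [EN, IV.2.12]. So the essential growth bound of $e^{s\mathcal L}$ is at most $-\sigma$. By the spectral decomposition [EN, V.3.1] there are $\nu_0\in(3\sigma/4,\sigma)$, $\eta>0$, a finite rank projection $P$ commuting with $\mathcal L$, and a Euclidean norm $|\cdot|$ on its range, such that

$$\|e^{s\mathcal L}(1-P)\|\le Ce^{-(\nu_0+\eta)s},\qquad(\mathcal Lz,z)\ge(-\nu_0+\eta)|z|^2\quad\text{for }z\in\operatorname{ran}P.$$

The difference of two solutions satisfies the linear equation with $U_\varphi$ replaced by the mean of their functions $U$. The same decomposition bounds the quadratic form of that operator from above. Hence $w(s)$ depends continuously on $w(0)$ while $\|w\|\le1$.

*The choice of the data.* Since $\Gamma(-\lambda-iy)$ never vanishes, the functions $H_\zeta$ with $\zeta\in C_c^\infty(0,\infty)$ are dense in $L^2$. So there is a linear map $z\mapsto\zeta_z\in C_c^\infty$ on $\operatorname{ran}P$ with $PH_{\zeta_z}=z$. All the $\zeta_z$ are supported in one compact interval.

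For small $\varepsilon$, choose $0\le f^0\in C_c^\infty$ with $f^0\ge\varphi/2$ on that interval and $\|H_{f^0}-H_\varphi\|\le\varepsilon$. This is possible since $\|H_\mu\|\le CM_\lambda(|\mu|)$ and $M_\lambda(\varphi)<\infty$. Put

$$z^0=P(H_{f^0}-H_\varphi),\qquad f_{in}^z=f^0+\zeta_{z-z^0},\qquad|z|\le\varepsilon .$$

These data are nonnegative for small $\varepsilon$, because $\varphi$ is continuous and positive. They satisfy $Pw(0)=z$ and $\|w(0)\|\le C\varepsilon$.

As long as $|Pw|\le2\varepsilon e^{-\nu_0s}$, Duhamel's formula for $(1-P)w$, (7.2) and a continuity argument give

$$\|w(s)\|\le C\varepsilon e^{-\nu_0s}.\tag{7.5}$$

When $e^{\nu_0s}|Pw|$ first reaches $\varepsilon$, its derivative is at least $\eta\varepsilon-C\varepsilon^{3/2}>0$. Suppose this happened for every $z$. The first such time $s(z)$ would be continuous in $z$ and would vanish for $|z|=\varepsilon$. Then $z\mapsto e^{\nu_0s(z)}Pw(s(z))$ would retract a ball onto its boundary, which is impossible. Hence, for some $z$, (7.5) holds for all $s\ge0$.

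For this solution, (7.2)–(7.4) show that $M_2(F_t)$ is bounded and tends to $M_{1+\alpha}(\varphi)^2/a=M_2(\varphi)$. In particular $M_2(f)\to\infty$, so $T=1/\sigma$. Together with $\Phi_{F_t}\to\Phi_\varphi$, this gives (i). Lemma 7.1 applies with $b=\lambda$ and $\nu=3\nu_0/4>\sigma/2$. ∎

### 7.2 Proof of Theorem 2.5.

We assume $\delta\le1/10$. Let $S=M_3/M_2$ and $ds/dt=M_2S^{-2\delta}$. Let $\mu_s$ be $S^2/M_2$ times the image of $f(t)$ under $x\mapsto x/S$. Its moments $m_k$ satisfy $m_2=m_3=1$. Since $m_1,m_4\ge1$, the hypothesis gives $m_1,m_4\le N$ at $s=0$. The transforms of $\mu_s$ solve

$$\partial_s\Phi=\tfrac12\psi^2-c_M\Phi-c_S(D-2)\Phi,\tag{7.6}$$

$$c_M=\partial_s\ln M_2=m_{1+\alpha}^2,\qquad c_S=\partial_s\ln S=3m_{1+\alpha}m_{2+\alpha}-m_{1+\alpha}^2 .$$

With $\Delta_r=(x+y)^r-x^r-y^r$, the moments solve

$$\partial_sm_r=\frac12\iint(xy)^\alpha\Delta_r\,\mu_s(dx)\mu_s(dy)-\big(c_M+(r-2)c_S\big)m_r .$$

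*Step 1: an invariant set.* Put $N_0=N+4$, $r_1=2-1/(16N_0)$ and $N_1=32N_0$. Define $y_1$ by $N_1y_1^{2-r_1}=1/10$, and let $N_2=N+20/y_1$. We claim that, for small $\delta$,

$$m_4\le N_0,\qquad m_{r_1}\le N_1,\qquad m_{8/5}\le N_2\qquad\text{for all }s.\tag{7.7}$$

These inequalities are strict at $s=0$. While they hold, $m_{1+\alpha}$ and $m_{2+\alpha}$ are $1+O(\delta)$, so $c_M=1+O(\delta)$ and $c_S=2+O(\delta)$. In Steps 1 and 2 all constants depend only on $N$. Since $m_{3+\alpha}\le m_4$, we get

$$\partial_sm_4\le3-m_4+O(\delta).$$

For $8/5\le r<2$ we have $\Delta_r\le2xy\max(x,y)^{r-2}\le2(xy)^{r/2}$. By (7.7), replacing $(xy)^\alpha$ by $xy$ changes the double integral by $O(\delta)$. For $y_0\le1$ we have $\max(x,y)^{r-2}\le y_0^{-1}+1_{x\le y_0}\,y^{r-2}$. Hence

$$\partial_sm_r\le y_0^{-1}+\Big(\int_{x\le y_0}x^2\mu_s+3-2r\Big)m_r+O(\delta).$$

For $r=r_1$ take $y_0=1/2$. The Paley–Zygmund inequality bounds the integral by $1-1/(4N_0)$, so the bracket is at most $-1/(8N_0)$. For $r=8/5$ take $y_0=y_1$, so that the bracket is at most $-1/10$. Thus each of the three moments has negative derivative if it reaches its bound, and (7.7) follows.

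In particular $c_M$ and $c_S$ are bounded. If $s$ stayed bounded, then $T$ would be finite with $M_2$ bounded. Hence $s\to\infty$ as $t\to T$.

*Step 2: contraction.* Let $\Phi_1(s)=\Phi(s)$ and $\Phi_2(s)=\Phi(s+s')$ for some $s'>0$. Put $W=\Phi_1-\Phi_2$, $\bar\psi=(\psi_1+\psi_2)/2$ and $\bar U=p^{-\alpha}\bar\psi$. By (7.7),

$$|W|\le C\min(p^4,p^{8/5}),\qquad\bar U\le\min\big((1+O(\delta))p^\delta,\ N_2\,p^{8/5-\lambda}\big).$$

So $\bar U\le1/10$ beyond some $p_0$ depending only on $N$, and $\bar U\le1+O(\delta)$ everywhere. Let

$$\omega=p^{7/2}(1+p/p_1)^{-11/6},$$

with $p_1$ so large that $D\omega\ge\frac{13}4\omega$ on $(0,p_0]$. Since $D\omega\ge\frac53\omega$ everywhere,

$$(2-\bar U)D\omega\ge\big(\tfrac{19}6-O(\delta)\big)\omega.\tag{7.8}$$

Let $\Lambda(s)=\sup|W|/\omega$. When $\Lambda>0$ the supremum is attained, in a compact set locally uniformly in $s$. Exchanging the two solutions if necessary, take a point $p$ with $W=\Lambda\omega$. There $DW=\Lambda D\omega$.

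Let $d_1,d_2,d_M,d_S$ be the differences of $m_{1+\alpha},m_{2+\alpha},c_M,c_S$ between the two solutions. We show in Appendix II that they are all $O(\delta\Lambda)$ and that, at the point $p$,

$$\psi_1-\psi_2\le\Lambda p^{-\alpha}(D\omega+C\delta\omega)+1_{p\le1}\big(d_1p-\tfrac12d_2p^2\big).\tag{7.9}$$

Subtracting the two equations (7.6), we obtain at this point

$$\partial_sW\le\Lambda\big[(\bar U-2)D\omega+3\omega+C\delta\omega\big]+E,$$

$$E=1_{p\le1}\,\bar\psi\,\big(d_1p-\tfrac12d_2p^2\big)-d_M\Phi_2-d_S(D-2)\Phi_2 .$$

For $p>1$ we have $|E|\le C\delta\Lambda p^{8/5}$. For $p\le1$ we insert

$$\bar\psi=\bar m_{1+\alpha}p-\tfrac12\bar m_{2+\alpha}p^2+O(p^3),\qquad\Phi_2=\tfrac12p^2-\tfrac16p^3+O(p^4),\qquad(D-2)\Phi_2=-\tfrac16p^3+O(p^4),$$

where bars denote means. The terms in $p^2$ and $p^3$ cancel, because $d_M=2\bar m_{1+\alpha}d_1$ and $d_M+d_S=3(\bar m_{1+\alpha}d_2+\bar m_{2+\alpha}d_1)$. In both cases $|E|\le C\delta\Lambda\omega$.

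By (7.8), the upper derivative of $\Lambda$ is at most $-\Lambda/10$ for small $\delta$. Hence $\Lambda(s)\le Ce^{-s/10}$, uniformly in $s'$.

*Step 3: the limit.* By Step 2 and (7.7), $x^2\mu_s$ converges narrowly to a limit $x^2\mu_\infty$. The coefficients $c_M,c_S$ converge exponentially to limits $c_M^\infty,c_S^\infty$, and $\mu_\infty$ is a stationary solution of (7.6). So $\mu_\infty/c_S^\infty$ solves (2.2) with $a=c_M^\infty/c_S^\infty=\frac12+O(\delta)$.

For small $\delta$ we have $16/5<\lambda+\gamma$. Since $\psi\le Cp^{8/5-\alpha}$, integrating (2.2) gives $\Phi\le Cp^\gamma$. Thus $\mu_\infty/c_S^\infty$ is one of the profiles of Theorem 2.2.

Finally, $S\sim c\exp(c_S^\infty s)$ and $ds/dt\sim cS^\sigma$. Therefore $T<\infty$, $ds/dt\sim R^\sigma/c_S^\infty$, and $S/R$ has a positive limit $r$. It follows that

$$\Phi_{F_t}(p)=R^\gamma S^{-\lambda}\frac{ds}{dt}\,\Phi_{\mu_s}(Sp/R)\ \longrightarrow\ r^{-\lambda}\Phi_{\mu_\infty}(rp)/c_S^\infty .$$

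The limit is the transform of a dilation of that profile. Since $x^2\mu_s$ converges narrowly, (i) holds. Lemma 7.1 applies with $b=8/5$ and $\nu=0$. ∎

## 8. Appendix I: Explicit barriers.

We use the monotone form of l'Hôpital's rule: if $u(0)=v(0)=0$, $v'>0$ and $u'/v'$ is strictly monotone, then $u/v$ is monotone in the same direction, with nonvanishing derivative.

**Proof of Lemma 4.1.** For $\mu=x^{a-3}e^{-x}$ we have

$$h=\Gamma(a)\int_0^1(1-t)(1+tp)^{-a}dt.$$

In the variable $\ln p$ this is a convolution of log-concave functions. It is therefore log-concave, which means that $\vartheta_a^0$ is nondecreasing. With $\kappa=\gamma-\alpha$,

$$p\,\ell=c\big[(1+p)^\kappa-1\big],\qquad p^2(D+a)h=c'\big[1+(1-a)p-(1+p)^{1-a}\big].$$

These formulas give $\vartheta_a^0\in\mathcal A_a$ and the continuity in $a$.

Put $y=\ln(1+p)$. The quotient of the derivatives of $p^2\ell^2$ and $p^2(D+a)h$ is a positive multiple of

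$$e^{(3\kappa-\gamma)y/2}\,\frac{\sinh(\kappa y/2)}{\sinh(ay/2)} .$$

For $a=a_+$ we have $3\kappa=\gamma$ and $\kappa<a$, so it is strictly decreasing. For $a=a_-$ we have $\kappa=1/2<a$, and it equals $(1-e^{-y/2})/(1-e^{-ay})$, which is strictly increasing. The rule transfers this monotonicity first to $\ell^2/(D+a)h$, and then to $\mathcal T_ah/h$. ∎

**Proof of (6.1).** We have $I(\ell_0^2)=\Gamma(\alpha)(1+p)^{-\alpha}$ and $(D+b)(1+p)^{-b}=b(1+p)^{-b-1}$. Hence $L=cJ_kV$ and $\ell_0=J_kV_0$, where

$$V=\frac{1-(1+p)^{-1-\alpha}}{(1+\alpha)p},\qquad V_0=\frac{k+(k-\frac12)p}{(1+p)^{3/2}} .$$

In particular $\operatorname{sl}L\le k$. Since $k\ge3/5$,

$$\operatorname{sl}V_0\le\frac{3p}{2(1+p)}-\frac p{p+6},\qquad\operatorname{sl}V=1-\frac1{(1+p)\,e(p)},\qquad e(p)=\int_0^1(1+tp)^\alpha dt .$$

Thus $\operatorname{sl}V>\operatorname{sl}V_0$ follows from

$$e(p)>1+\frac{p(4-p)}{12-2p+p^2}.$$

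This is obvious for $p\ge4$. For $p<4$ the right hand side is at most $1+p/3-p^2/36$, while $\alpha\ge4/5$ gives $e(p)\ge1+2p/5-2p^2/75$.

By the rule above, $\operatorname{sl}L>\operatorname{sl}\ell_0=\frac p{2(1+p)}$ on $(0,\infty)$. The inequality remains strict at both ends:

$$\lim_{p\to0}\frac{\operatorname{sl}L}p=\frac{(2+\alpha)k}{2(1+k)}\ge\frac{21}{40}>\frac12,\qquad\lim_{p\to\infty}\operatorname{sl}L=k>\frac12 .$$

Hence (6.1) holds for $r$ close to $1$. ∎

## 9. Appendix II: Proof of (7.9).

Let $c_\delta=\alpha/\Gamma(\delta)=\delta+O(\delta^2)$. Using $x^\alpha=c_\delta\int_0^\infty(1-e^{-qx})q^{-1-\alpha}dq$, integration by parts and the equality of the second moments, we find

$$\psi_1(p)-\psi_2(p)=c_\delta\int_0^\infty\big[W(p+q)-W(p)-W(q)\big]\frac{dq}{q^{1+\alpha}},$$

$$d_1=c_\delta(1+\alpha)\int_0^\infty\frac{W\,dq}{q^{2+\alpha}},\qquad d_2=-c_\delta(1+\alpha)(2+\alpha)\int_0^\infty\frac{W\,dq}{q^{3+\alpha}} .$$

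The exponents of $\omega$ satisfy $5/3<1+\alpha$ and $2+\alpha<7/2<3+\alpha$, uniformly for $\delta\le1/10$. Since $|W|\le\Lambda\omega$, we get $d_1,d_2=O(\delta\Lambda)$, and then $d_M,d_S=O(\delta\Lambda)$. Call a term *negligible* if it is $O(\delta\Lambda p^{-\alpha}\omega(p))$.

For $q<p$, the contact at $p$ gives

$$W(p+q)-W(p)\le\Lambda\big(q\,\omega'(p)+Cq^2p^{-2}\omega(p)\big).$$

The contribution of $W(q)$ is negligible. So the range $q<p$ contributes at most $\Lambda p^{-\alpha}D\omega$ plus a negligible term.

Up to a negligible term, the range $q>p$ contributes

$$c_\delta\int_{2p}^\infty W(q)\big[(q-p)^{-1-\alpha}-q^{-1-\alpha}\big]dq .$$

For $p>1$ this is itself negligible, since the bracket is $O(pq^{-2-\alpha})$ and $\omega(q)\le C(q/p)^{5/3}\omega(p)$.

For $p\le1$ we expand the bracket as

$$(1+\alpha)\,p\,q^{-2-\alpha}+\tfrac12(1+\alpha)(2+\alpha)\,p^2q^{-3-\alpha}+O(p^3q^{-4-\alpha}).$$

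The remainder is negligible, because $\omega(q)\le(q/p)^{7/2}\omega(p)$. Extending the integrals of the first two terms to $(0,2p)$ is also negligible, and turns them into $d_1p-\frac12d_2p^2$. This proves (7.9). ∎
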